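\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arccot}{arccot}

\title{A Short Proof of Improved Individual Li--Yau Bounds\\
for Dirichlet Eigenvalues via a Volterra Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
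Let $\lambda_k$ denote the $k$th Dirichlet eigenvalue of an arbitrary open
set $\Omega\subset\R^n$ of finite measure, $n\geq2$. Wang and Xie recently
proved that $\lambda_k$ is at least $C_n^{\mathrm{new}}$ times the Weyl term,
where $C_n^{\mathrm{new}}$ is defined by a nonlinear variational problem. We
give a short proof of their theorem by a different method, which yields a
larger coefficient in closed form:
\[
\lambda_k\geq K_n^{-2/n}(2\pi)^2\omega_n^{-2/n}|\Omega|^{-2/n}k^{2/n},
\qquad
K_n=\frac{2\omega_{n-1}}{\omega_n\sqrt{n+1}}\Bigl(1+\frac1n\Bigr)^{n/2}.
\]
We show that $K_n^{-2/n}>C_n^{\mathrm{new}}$ in every dimension. In the plane
the coefficient rises from about $0.681$ to $\pi/(2\sqrt3)\approx0.907$. The
proof consists of a determinant identity for matrices and one completed square
for an explicit Volterra operator on $L^2(\Omega)$. It uses no commutator
identities, sum rules, or coupled projections. The coefficient remains smaller
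than the value one conjectured by P\'olya.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Let $n\geq2$, let $\Omega\subset\R^n$ be open with $0<V=|\Omega|<\infty$, and
list the eigenvalues of its Dirichlet Laplacian with multiplicity as
$0<\lambda_1\leq\lambda_2\leq\cdots$. We write $\omega_n$ for the volume of
the unit ball and put
\[
C_n=(2\pi)^2\omega_n^{-2/n}.
\]
By Weyl's law, $\lambda_k$ is asymptotic to $C_nV^{-2/n}k^{2/n}$. P\'olya
conjectured that this expression is a lower bound at every index, and proved it
for tiling domains \cite{Polya1961}. For general sets, Berezin
\cite{Berezin1972} and Li and Yau \cite{LiYau1983} obtained the averaged bound
\begin{equation}\label{eq:li-yau}
\sum_{j=1}^k\lambda_j\geq
L_k^{\mathrm{LY}}:=\frac n{n+2}C_nV^{-2/n}k^{1+2/n},
\end{equation}
which gives P\'olya's inequality up to the factor $n/(n+2)$.

Wang and Xie raised this factor twice, first to a constant
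$c_n^{\mathrm{env}}$ in \cite{WangXieEnvelope} and then to a constant
$C_n^{\mathrm{new}}$, whose definition is recalled in \eqref{eq:Cnew}. Their
main theorem \cite[Theorem~4.1]{WangXie} states that
\begin{equation}\label{eq:wang-xie}
\lambda_k\geq C_n^{\mathrm{new}}C_nV^{-2/n}k^{2/n}
\end{equation}
for all $\Omega$ as above and all $k\geq1$. Its proof derives a commutator
trace identity from the Thomas--Reiche--Kuhn sum rule, couples a scalar and a
vector Fourier density through a nonlinear inequality, eliminates one density,
optimizes over the other, and finally removes a boundedness assumption by
exhaustion.

We give a proof of \eqref{eq:wang-xie} that needs none of these steps. It leads
directly to the stronger bound
\begin{equation}\label{eq:intro-main}
\lambda_k\geq K_n^{-2/n}C_nV^{-2/n}k^{2/n},
\qquad
K_n=\frac{2\omega_{n-1}}{\omega_n\sqrt{n+1}}\Bigl(1+\frac1n\Bigr)^{n/2},
\end{equation}
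where $C_n^{\mathrm{new}}<K_n^{-2/n}<1$. For example, $K_2=2\sqrt3/\pi$ and
$K_3=2/\sqrt3$.

The idea is visible on an interval of length $V$. Fix $\Lambda>\lambda_k$ and
let $T$ be $\sqrt\Lambda$ times the operator of indefinite integration. The
derivatives of the first $k$ eigenfunctions span a space on which $T+T^*$
vanishes and $T$ increases norms. The sharp bound $\pi k\leq\sqrt\Lambda\,V$
then reads
\[
\pi k\leq\Tr(T+T^*).
\]
In this form the inequality holds for every Volterra operator with
$T+T^*\geq0$ that has such a subspace. In $\R^n$ we apply it to the operator
that integrates in the first variable and convolves with a fixed kernel in the
others.

We now describe the closest earlier work. Besides the two papers of Wang and
Xie, there is the bound of Speciel \cite{Speciel}, who obtained the coefficient
$2/3$ for bounded planar open sets from a commutator trace. The coefficient one
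is known for balls \cite{FLPS2023} and, by a recent theorem of Tang and Wang
\cite{TangWang}, for bounded simply connected planar domains. On those classes
these results are stronger than \eqref{eq:intro-main}, which in turn has no
restriction on dimension, topology, or regularity.

The method also has predecessors. Counting eigenvalues by a sum of phases is
the principle of the matrix Pr\"ufer transformation \cite{Barrett1957}. Tang
and Wang likewise bound a sum of phases by a trace proportional to the area,
using a unitary transport along boundary curves and the Dirichlet-to-Neumann
map. Our Lemma~\ref{lem:count} is an elementary relative of Kre\u{\i}n's
theorem, which uses determinants to control one Hermitian part of a Volterra
operator by the trace norm of the other; see \cite{GohbergKrein1970}. Singling
out one coordinate is familiar from Laptev and Weidl \cite{LaptevWeidl2000},
and the truncated parabola in \eqref{eq:h-w} is the weight in Berezin's
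inequality. No result of these works is needed in the proofs.

Section~\ref{sec:preliminaries} proves the counting lemma, and
Section~\ref{sec:operator} constructs the operator.
Section~\ref{sec:main} deduces \eqref{eq:intro-main} and then
\eqref{eq:wang-xie}. The paper \cite{WangXie} also contains an independent
refinement of \eqref{eq:li-yau}; for completeness, Section~\ref{sec:sum}
gives a shortened version of its proof. The last section locates the
remaining loss.

\section{Preliminaries}\label{sec:preliminaries}

All Hilbert spaces are complex and separable, and $\wh u$ is the unitary
Fourier transform of the zero extension of $u$. The function $\arccot$ takes
values in $(0,\pi)$, so that $\arccot\mu$ is the argument of $\mu+\ii$. A
\emph{Volterra operator} is a compact operator $T$ such that
$\|T^\ell\|^{1/\ell}\to0$ as $\ell\to\infty$.

\begin{lemma}[Phase sum of a matrix]\label{lem:phase}
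Let $A$ be a square matrix whose eigenvalues have modulus at most $\rho<1$, and
suppose that $S=A+A^*$ is positive definite. Then
\[
\Tr\arccot\bigl(S^{-1/2}(I-A^*A)S^{-1/2}\bigr)\leq\frac{\Tr S}{1-\rho^2}.
\]
\end{lemma}

\begin{proof}
For $0<s\leq1$ consider the Hermitian matrix
$H_s=(sS)^{-1/2}(I-s^2A^*A)(sS)^{-1/2}$. Then
\[
(sS)^{1/2}(H_s+\ii I)(sS)^{1/2}=I-s^2A^*A+\ii sS=(I+\ii sA^*)(I+\ii sA).
\]
Let $\tau_j$ be the eigenvalues of $A$ with algebraic multiplicity. Their real
parts are positive because $S>0$. Taking determinants gives
\[
\det(sS)\det(H_s+\ii I)=\prod_j\bigl(1-s^2|\tau_j|^2+2\ii s\re\tau_j\bigr).
\]
Comparing arguments, we find that
\begin{equation}\label{eq:phase}
\Tr\arccot H_s=\sum_j\arctan\frac{2s\re\tau_j}{1-s^2|\tau_j|^2}
\end{equation}
modulo $2\pi$. Both sides are continuous in $s$. Both tend to zero as
$s\downarrow0$, since all eigenvalues of $H_s=s^{-1}S^{-1}+O(s)$ tend to
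$+\infty$. Hence \eqref{eq:phase} holds exactly. Now take $s=1$, and use
$\arctan x\leq x$ for $x\geq0$ and $\sum_j2\re\tau_j=\Tr S$.
\end{proof}

\begin{lemma}[Counting by the trace]\label{lem:count}
Let $T$ be a Volterra operator with $T+T^*\geq0$. Suppose that
$\mathcal E\subset\Ker(T+T^*)$ is a $k$-dimensional subspace such that
$\|Tv\|>\|v\|$ for all nonzero $v\in\mathcal E$. Then
\[
\pi k\leq\Tr(T+T^*).
\]
\end{lemma}

\begin{proof}
Fix $0<\rho<1$ and choose $\ell$ with $\|T^\ell\|<\rho^\ell$. Since $T$ is
compact, $PTP\to T$ in norm as finite-rank orthogonal projections $P$ increase
to the identity. We can therefore fix such a $P$ with
$\mathcal E+T\mathcal E\subset\Ran P$ and $\|(PTP)^\ell\|<\rho^\ell$. For small
$\varepsilon>0$, the operator $A=PTP+\varepsilon I$ on $\Ran P$ then satisfies
the hypotheses of Lemma~\ref{lem:phase}.

Choose $\delta>0$ with $\|Tv\|^2\geq(1+\delta)\|v\|^2$ on $\mathcal E$. For
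$v\in\mathcal E$ we have $Av=Tv+\varepsilon v$ and $\re\langle Tv,v\rangle=0$,
so that
\[
\langle Sv,v\rangle=2\varepsilon\|v\|^2,
\qquad
\langle(I-A^*A)v,v\rangle\leq-\delta\|v\|^2.
\]
By the min--max principle on $S^{1/2}\mathcal E$, at least $k$ eigenvalues of
$S^{-1/2}(I-A^*A)S^{-1/2}$ are at most $-\delta/(2\varepsilon)$. As $\arccot$
is positive and decreasing, Lemma~\ref{lem:phase} gives
\[
k\arccot\Bigl(-\frac\delta{2\varepsilon}\Bigr)
\leq\frac{\Tr(T+T^*)+2\varepsilon\rank P}{1-\rho^2}.
\]
Let $\varepsilon\downarrow0$, and then $\rho\downarrow0$.
\end{proof}

\section{A Volterra Operator on the Domain}\label{sec:operator}

Write $x=(x_1,x')\in\R\times\R^{n-1}$. Given $\Lambda,b>0$, set
\begin{equation}\label{eq:h-w}
h(\xi')=\frac{(\Lambda+b^2-|\xi'|^2)_+}{2b},
\qquad
w(x')=(2\pi)^{1-n}\int_{\R^{n-1}}h(\xi')e^{\ii x'\cdot\xi'}\dd\xi'.
\end{equation}
The function $w$ is real and even, and $|w|\leq w(0)$. Define $T$ on
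$L^2(\Omega)$ by
\begin{equation}\label{eq:T}
(Tv)(x)=\int_{\{y\in\Omega:\ y_1<x_1\}}w(x'-y')\,v(y)\dd y,
\qquad x\in\Omega.
\end{equation}

\begin{proposition}[Trace and action on derivatives]\label{prop:T}
The operator $T$ is a Volterra operator, $T+T^*\geq0$, and
$\Tr(T+T^*)=w(0)V$. For every $u\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:expansion}
(T+T^*)\partial_1u=0,
\qquad
\|T\partial_1u\|^2-\|\partial_1u\|^2\geq\Lambda\|u\|^2-\|\nabla u\|^2.
\end{equation}
\end{proposition}

\begin{proof}
The kernel of $T$ is bounded and $V<\infty$, so $T$ is Hilbert--Schmidt. The
kernel of $T^\ell$ is an integral over $\ell-1$ points of $\Omega$ with
decreasing first coordinates. By permutation symmetry, these configurations
have measure $V^{\ell-1}/(\ell-1)!$. Thus
$\|T^\ell\|\leq(w(0)V)^\ell/(\ell-1)!$, and $T$ is a Volterra operator.

The kernel of $T+T^*$ is $w(x'-y')$. With $e_{\xi'}(x)=e^{\ii x'\cdot\xi'}$,
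this means that
\[
\langle(T+T^*)v,v\rangle
=(2\pi)^{1-n}\int_{\R^{n-1}}h(\xi')\,|\langle v,e_{\xi'}\rangle|^2\dd\xi'\geq0.
\]
Summing over an orthonormal basis and using $\|e_{\xi'}\|^2=V$ gives the trace
$w(0)V$.

Let $u\in C_c^\infty(\Omega)$. Integrating first in $y_1$, we obtain
$(T+T^*)\partial_1u=0$ and
\[
(T\partial_1u)(x)=\int_{\R^{n-1}}w(x'-y')\,u(x_1,y')\dd y',
\qquad x\in\Omega.
\]
The right-hand side is the Fourier multiplier $h(\xi')$ applied to $u$. Since
$u$ vanishes outside $\Omega$, it follows that
$\langle T\partial_1u,u\rangle=\int h(\xi')|\wh u(\xi)|^2\dd\xi$. Expanding
$\|T\partial_1u-bu\|^2\geq0$ now gives
\[
\|T\partial_1u\|^2
\geq\int_{\R^n}\bigl(2bh(\xi')-b^2\bigr)|\wh u(\xi)|^2\dd\xi
\geq\int_{\R^n}\bigl(\Lambda-|\xi'|^2\bigr)|\wh u(\xi)|^2\dd\xi.
\]
Subtracting $\|\partial_1u\|^2=\int\xi_1^2|\wh u(\xi)|^2\dd\xi$ proves
\eqref{eq:expansion}.
\end{proof}

\section{A Universal Eigenvalue Constant in Closed Form}\label{sec:main}

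\begin{theorem}[Individual bound]\label{thm:main}
For every open set $\Omega\subset\R^n$, $n\geq2$, of measure $V\in(0,\infty)$
and every $k\geq1$,
\[
\lambda_k(\Omega)\geq K_n^{-2/n}C_nV^{-2/n}k^{2/n},
\]
with $K_n$ as in \eqref{eq:intro-main}.
\end{theorem}

\begin{proof}
Let $\Lambda>\lambda_k$. Approximating the first $k$ eigenfunctions in
$H_0^1(\Omega)$, we find a $k$-dimensional space $E\subset C_c^\infty(\Omega)$
on which $\Lambda\|u\|^2-\|\nabla u\|^2$ is positive definite. Since
$\partial_1$ is injective on $C_c^\infty(\Omega)$, the space
$\mathcal E=\partial_1E$ also has dimension $k$. By Proposition~\ref{prop:T},
Lemma~\ref{lem:count} applies to it and yields
\[
\pi k\leq w(0)V
=\frac{V}{(2\pi)^{n-1}}\,
\frac{\omega_{n-1}(\Lambda+b^2)^{(n+1)/2}}{(n+1)\,b}.
\]
For $b^2=\Lambda/n$ this is $k\leq K_n(2\pi)^{-n}\omega_nV\Lambda^{n/2}$. Let
$\Lambda\downarrow\lambda_k$.
\end{proof}

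\subsection{Strict comparison with the commutator-coupled coefficient}

To deduce \eqref{eq:wang-xie}, it remains to compare two numbers. Put $p=n/2$,
$m(t)=\min\{1,1/t\}$, and
$\Psi(t,u)=u\bigl[\sqrt t\,u-\sqrt{(1-u)(1-tu)}\bigr]_+^2$. The coefficient of
Wang and Xie is defined by
\begin{equation}\label{eq:Cnew}
\begin{aligned}
J_n(a)&=p\int_0^a\max_{0\leq u\leq m(t)}
\Bigl\{(a-t)u-\frac1p\Psi(t,u)\Bigr\}\,t^{p-1}\dd t,\\
C_n^{\mathrm{new}}&=\sup_{a>1}\Bigl(\frac{a-1}{J_n(a)}\Bigr)^{1/p}.
\end{aligned}
\end{equation}
We do not need to solve this problem. One test value, $u=1/(1+t)$, is enough;
it was used in \cite{WangXie} to show that $C_n^{\mathrm{new}}<1$.

\begin{proposition}[Comparison of the coefficients]\label{prop:comparison}
Let $\gamma_n=(1+1/n)^n$. For every $n\geq2$,
\[
C_n^{\mathrm{new}}\leq(\gamma_n/2)^{-2/n}<K_n^{-2/n}.
\]
In particular, Theorem~\ref{thm:main} implies \eqref{eq:wang-xie} for every
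open set of finite positive measure and every $k\geq1$.
\end{proposition}

\begin{proof}
\emph{Step 1: $J_n(a)\geq(a-1)\gamma_n/2$.}
The value $u=1/(1+t)$ is admissible and makes $\Psi$ vanish. Substitute
$t=r^2$. Since $1/(1+r^2)\geq1-r/2$,
\[
J_n(a)\geq n\int_0^\infty\Bigl(\frac{a+1}{1+r^2}-1\Bigr)_+r^{n-1}\dd r
\geq n\int_0^{1+1/n}\Bigl((a+1)\Bigl(1-\frac r2\Bigr)-1\Bigr)r^{n-1}\dd r.
\]
On $[0,1+1/n]$ the measure $nr^{n-1}\dd r$ has mass $\gamma_n$ and barycenter
$1$. The last expression therefore equals $(a-1)\gamma_n/2$.

\smallskip\noindent
\emph{Step 2: $K_n<\gamma_n/2$.}
Put
\[
Q_n=\Bigl(\frac{2K_n}{\gamma_n}\Bigr)^2
=\frac{16\,\omega_{n-1}^2}{(n+1)\,\omega_n^2\,\gamma_n}.
\]
Then $Q_2=256/(27\pi^2)<1$ and $Q_3=243/256<1$. The relation
$\omega_{n+2}=2\pi\omega_n/(n+2)$ gives
\[
\frac{Q_{n+2}}{Q_n}
=\Bigl(1+\frac1{(n+1)(n+3)}\Bigr)\frac{\gamma_n}{\gamma_{n+2}}.
\]
This ratio is less than one, because differentiation of $x\log(1+1/x)$ shows
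that
\[
\log\frac{\gamma_{n+2}}{\gamma_n}
=\int_n^{n+2}\Bigl[-\log\Bigl(1-\frac1{x+1}\Bigr)-\frac1{x+1}\Bigr]\dd x
\geq\int_n^{n+2}\frac{\dd x}{2(x+1)^2}=\frac1{(n+1)(n+3)}.
\]
Hence $Q_n<1$ for all $n\geq2$.
\end{proof}

This completes the proof of the theorem of Wang and Xie.

\begin{remark}[The earlier coefficients]
The chain $n/(n+2)<c_n^{\mathrm{env}}<C_n^{\mathrm{new}}<1$ that accompanies
\eqref{eq:wang-xie} concerns only the definition \eqref{eq:Cnew}. Its last
inequality follows from $\gamma_n>2$. For the others we recall the argument of
\cite{WangXie}. Deleting $\Psi$ from \eqref{eq:Cnew} defines
$c_n^{\mathrm{env}}$. Replacing also $m$ by $1$ turns the integral into
$a^{p+1}/(p+1)$ and the supremum into $n/(n+2)$. Each change strictly increases
the integral for every $a>1$, since $\Psi(t,m(t))>0$ for $t>0$ and $m(t)<1$ for
$t>1$. Both modified suprema are attained, as the quotients are continuous and
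tend to zero at both ends of $(1,\infty)$. The inequalities are therefore
strict.
\end{remark}

\subsection{Size of the constants}

Log-convexity of the Gamma function gives
$(\omega_{n-1}/\omega_n)^2\leq(n+1)/(2\pi)$, and hence
\[
K_n<\sqrt{2e/\pi}<1.32 .
\]
By Theorem~\ref{thm:main}, the Dirichlet counting function is thus less than
$1.32$ times its Weyl term in every dimension. Table~\ref{tab:constants} lists
some rounded coefficients; no proof depends on them.

\begin{table}[ht]
\centering
\caption{Coefficients of $C_nV^{-2/n}k^{2/n}$ in lower bounds for $\lambda_k$.
The columns $c_n^{\mathrm{env}}$ and $C_n^{\mathrm{new}}$ are the numerical
values reported in \cite{WangXie}.}\label{tab:constants}
\medskip
\begin{tabular}{@{}ccccc@{}}
\toprule
$n$ & $n/(n+2)$ & $c_n^{\mathrm{env}}$ & $C_n^{\mathrm{new}}$ & $K_n^{-2/n}$\\
\midrule
2 & 0.5000 & 0.5383 & 0.6812 & 0.9069\\
3 & 0.6000 & 0.6222 & 0.7483 & 0.9086\\
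5 & 0.7143 & 0.7246 & 0.8239 & 0.9274\\
6 & 0.7500 & 0.7577 & 0.8471 & 0.9352\\
10 & 0.8333 & 0.8365 & 0.9001 & 0.9554\\
\bottomrule
\end{tabular}
\end{table}

\section{The Accompanying Sum Estimate}\label{sec:sum}

This section is independent of the preceding ones. It follows the argument of
\cite{WangXie}, except that the Cauchy--Schwarz inequality replaces the
spectral analysis of the concentration operator. Boundedness of $\Omega$ is
then unnecessary.

Let $M=V/(2\pi)^n$, and define $R_k$ by $M\omega_nR_k^n=k$. The function
$\varrho=|\wh{\ind_\Omega}|^2/V$ is a probability density bounded by $M$. Let
$\omega_n\Phi(s)$ be the volume common to two unit balls whose centers are at
distance $s$. With $q=1+2/n$, set
\[
\theta_k=\Bigl(\int_{\R^n}\varrho(z)\,\Phi(|z|/R_k)\dd z\Bigr)^{1/2},
\qquad
\mathcal C_k^{(2)}=\theta_k^q+(2-\theta_k)^q-1.
\]

\begin{theorem}[Sum bound of Wang and Xie]
For every $k\geq1$ one has
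$\sum_{j=1}^k\lambda_j\geq\mathcal C_k^{(2)}L_k^{\mathrm{LY}}$. The sequence
$\mathcal C_k^{(2)}$ decreases strictly to one, and
\[
\mathcal C_k^{(2)}-1\geq\frac{n+2}{2(n+1)^2}\,\alpha_n^2\,k^{-2/n},
\qquad
\alpha_n=\frac{\omega_{n-1}}{\omega_n}\Bigl(\frac34\Bigr)^{(n-1)/2}.
\]
\end{theorem}

\begin{proof}
Let $F=\sum_{j\leq k}|\wh\phi_j|^2$, where the $\phi_j$ are orthonormal
eigenfunctions. Then $F$ has mass $k$ and second moment
$\sum_{j\leq k}\lambda_j$, and $F\leq M$ by Bessel's inequality. The operator
$G$ on $L^2(\Omega)$ with kernel
$(2\pi)^{-n}\int_{B_{R_k}}e^{\ii(x-y)\cdot\xi}\dd\xi$ satisfies
\[
\|G\|_{\mathrm{HS}}^2
=M\int_{B_{R_k}}\int_{B_{R_k}}\varrho(\xi-\eta)\dd\xi\dd\eta=k\theta_k^2.
\]
Hence $\int_{B_{R_k}}F=\sum_{j\leq k}\langle G\phi_j,\phi_j\rangle
\leq\sqrt k\,\|G\|_{\mathrm{HS}}=k\theta_k$. Let $F_*$ equal $M$ where
$(|\xi|/R_k)^n\in[0,\theta_k]\cup[1,2-\theta_k]$, and zero elsewhere. It has
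mass $k$, and it gives every ball centered at the origin at least as much mass
as $F$ does. Therefore
\[
\sum_{j=1}^k\lambda_j\geq\int_{\R^n}|\xi|^2F_*\dd\xi
=\frac{kR_k^2}q\,\mathcal C_k^{(2)}=\mathcal C_k^{(2)}L_k^{\mathrm{LY}}.
\]

Next, $\Phi$ vanishes for $s\geq2$, and
\[
1-\Phi(s)=\frac{2\omega_{n-1}}{\omega_n}\int_0^{s/2}(1-r^2)^{(n-1)/2}\dd r,
\qquad0\leq s\leq2.
\]
Since $\varrho>0$ near the origin, $\theta_k$ increases strictly to one, so
$\mathcal C_k^{(2)}$ decreases strictly to one. Moreover, $1-\Phi$ is
nondecreasing and $1-\Phi(s)\geq\alpha_ns$ on $[0,1]$. Comparing $\varrho$ with
$M\ind_{B_{R_1}}$ in the same way as $F$ with $F_*$, we obtain
\[
2(1-\theta_k)\geq1-\theta_k^2
\geq M\int_{B_{R_1}}\frac{\alpha_n|z|}{R_k}\dd z
=\frac n{n+1}\alpha_nk^{-1/n}.
\]
For $1<q\leq2$ the binomial coefficients $\binom q{2j}$ are nonnegative. Thus
$\mathcal C_k^{(2)}-1\geq q(q-1)(1-\theta_k)^2$, and $q(q-1)=2(n+2)/n^2$ gives
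the stated bound.
\end{proof}

\section{Conclusion and Outlook}\label{sec:conclusion}

The individual bound of Wang and Xie follows, with a larger coefficient, from
the phase identity \eqref{eq:phase} and the inequality
$\|T\partial_1u-bu\|^2\geq0$. The geometry of $\Omega$ enters the final
estimate only through the trace $w(0)V$.

The distance to P\'olya's conjecture has a simple description. As a function of
$|\xi'|^2$, the weight $h$ is the positive part of a tangent line to
$(\Lambda-|\xi'|^2)^{1/2}$, and for $b^2=\Lambda/n$,
\[
K_n=\frac{\int_{\R^{n-1}}h(\xi')\dd\xi'}
{\int_{\R^{n-1}}(\Lambda-|\xi'|^2)_+^{1/2}\dd\xi'}>1.
\]
The square root itself would give the coefficient one, but our proof of
\eqref{eq:expansion} does not apply to it. Any nonnegative even weight of
smaller integral for which \eqref{eq:expansion} remains true, on all open sets
or on a restricted class, would improve the coefficient on that class.

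\end{document}
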